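# Beyond Ancona's constant: Hardy inequalities in simply connected planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hardy constant of every simply connected proper subdomain of the plane is at least 4/49, improving Ancona's bound 1/16. We improve the Laptev–Sobolev bound under an exterior cone condition for every angle other than the convex one. We also show that a comb domain has a smaller Hardy constant than the slit plane.

## 1. Known and new results

For a domain $\Omega\subsetneq\mathbb C$ let $\delta(z)=\operatorname{dist}(z,\partial\Omega)$. The Hardy constant $H(\Omega)$ is the largest $c$ such that
$$\int_\Omega|\nabla u|^2\ \ge\ c\int_\Omega\frac{|u|^2}{\delta^2},\qquad u\in C_0^1(\Omega).$$
It suffices to consider real $u$. Let $H^*$ be the infimum of $H(\Omega)$ over simply connected $\Omega$.

**Previous results.**

* Ancona [A] proved $H^*\ge 1/16$ in 1986, using Koebe's one-quarter theorem.
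* Say that $\Omega$ satisfies the *$\theta$-cone condition* if every boundary point is the vertex of an infinite open sector of opening $2\theta$ containing $\Omega$. For $\pi/2\le\theta\le\pi$, Laptev and Sobolev [LS] proved that then $H(\Omega)\ge(\pi/4\theta)^2$. Weighted and higher-dimensional results of this type are in [DP].
* Davies [D] determined the Hardy constants of sectors. That of the slit plane is $c_*\approx0.2054$, so $H^*\le c_*$. Barbatis and Tertikas [BT1, BT2] computed the constants of quadrilaterals and of some other domains in terms of those of sectors.

Barbatis's survey [B, Problem 1] records $H^*\in[1/16,c_*]$ as the state of knowledge and proposes narrowing this interval. I know of no later improvement of either end. (The second theorem of [LS] concerns exterior discs. For bounded domains with small in-radius, Avkhadiev has since obtained the sharp constant $1/4$ in that setting; see [B, §2].)

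**Theorem 1.** *Every simply connected domain $\Omega\subsetneq\mathbb C$ satisfies $H(\Omega)\ge 4/49$. That is,*
$$\|u/\delta\|_{L^2(\Omega)}\le\tfrac72\,\|\nabla u\|_{L^2(\Omega)},\qquad u\in C^1_0(\Omega).$$

For $\beta>0$ let $r(\beta)\in(0,\frac12)$ be the unique root of
$$(\pi+\beta)\,r+\arcsin 2r=\pi. \tag{1}$$
List the signed exterior angles of a simple polygon in cyclic order, counting them as negative at re-entrant vertices. We say that the polygon *turns back by at most $\beta$* if every sum of consecutive exterior angles is at least $-\beta$.

**Theorem 2.**

(a) *If a simple polygon $\Omega$ turns back by at most $\beta$, then $H(\Omega)\ge r(\beta)^2$.*

(b) *If $\Omega$ satisfies the $\theta$-cone condition with $\pi/2<\theta\le\pi$, then*
$$H(\Omega)\ \ge\ r(4\theta-2\pi)^2\ >\ \Big(\frac{\pi}{4\theta}\Big)^2 .$$
*Moreover $r(4\theta-2\pi)^2\ge\frac14-(\theta-\frac\pi2)^2$.*

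(c) *If $\Omega$ is close-to-convex, in particular if it is starlike, then $H(\Omega)\ge r(\pi)^2>0.135$.*

Thus the loss from the convex value $1/4$ is at most quadratic in $\theta-\pi/2$, whereas in [LS] it is linear. Theorems 1 and 2 together give the following approximate values.

| $\theta$ | $7\pi/12$ | $2\pi/3$ | $3\pi/4$ | $5\pi/6$ | $\pi$ |
|---|---|---|---|---|---|
| [LS] | 0.184 | 0.141 | 0.111 | 0.090 | 0.0625 |
| this paper | 0.216 | 0.171 | 0.135 | 0.109 | 0.0816 |

**Theorem 3.** *The comb $\Omega_0=\mathbb R^2\setminus\big(2\mathbb Z\times(-\infty,0]\big)$ satisfies $H(\Omega_0)<c_*$.*

So the slit plane is not extremal, even under the $\pi$-cone condition, and
$$\frac4{49}\le H^*<c_* .$$
The lower bounds are not claimed to be sharp, and the exact value of $H^*$ remains open.

## 2. Proof of Theorem 1

Ancona applies Koebe's estimate at every point. We use the fact that it cannot be nearly sharp on average, and turn the averaged estimate into a positive supersolution.

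Let $f:\mathbb D\to\Omega$ be a conformal bijection. Put $p=1-|w|^2$, and let $d^2w$ denote area measure. The hyperbolic area and Laplacian are $d\mu=4p^{-2}d^2w$ and $\Delta_h=\frac14p^2\Delta$. Set
$$U(w)=\left(\frac{p\,|f'(w)|}{\delta(f(w))}\right)^2 .$$
By conformal invariance of the Dirichlet integral, Theorem 1 is equivalent to
$$\int_{\mathbb D}Uu^2\,d\mu\le 49\int_{\mathbb D}|\nabla u|^2\,d^2w,\qquad u\in C_0^1(\mathbb D). \tag{2}$$

We use the following classical facts about a univalent function $F(z)=z+a_2z^2+a_3z^3+\cdots$ on $\mathbb D$.

* $|a_2|\le2$ and $|a_3-a_2^2|\le1$ [Du, Ch. 2].
* (Fekete–Szegő [Du, Ch. 3].) $|a_3-\lambda a_2^2|\le1+2e^{-2\lambda/(1-\lambda)}$ for $0<\lambda<1$.
* (Prawitz; this is [HS, Theorem 2.1] written in coefficients.) If $0<t\le1$ and $(z/F(z))^t=\sum_{n\ge0}c_nz^n$ with $c_0=1$, then
$$\sum_{n\ge0}(n-t)|c_n|^2\le0. \tag{3}$$

Consider the Koebe transforms
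$$f_w(z)=\frac{f\big(\frac{z+w}{1+\bar wz}\big)-f(w)}{p\,f'(w)}=z+a_2(w)z^2+a_3(w)z^3+\cdots,$$
and put $A=a_2(w)$ and $S=a_3(w)-a_2(w)^2$.

### 2.1. A pointwise bound

**Lemma 4.** *We have $U\le 6+W$, where $W=2.2\,|A|^2+1.42\,|S|^2$. Also $0\le W\le10.22$.*

*Proof.* The function $f_w$ omits a value $\omega$ with $|\omega|^{-2}=U(w)$. The univalent function $f_w/(1-f_w/\omega)=z+b_2z^2+b_3z^3+\cdots$ has $b_2=A+1/\omega$ and $b_3-b_2^2=S$. The Fekete–Szegő inequality with $\lambda=1/5$ gives
$$|S+\tfrac45b_2^2|\le1+2e^{-1/2}<2.214 .$$
Therefore
$$U=|b_2-A|^2\le\tfrac{11}5|A|^2+\tfrac{11}6|b_2|^2\le2.2\,|A|^2+\tfrac{55}{24}\,(2.214+|S|).$$
Now $\frac{55}{24}\cdot2.214<5.074$, and $\frac{55}{24}|S|\le0.925+1.42|S|^2$ by the arithmetic–geometric mean inequality. The bound on $W$ follows from $|A|\le2$ and $|S|\le1$. ∎

### 2.2. Averaged bounds

The idea of integrating the area theorem over all Koebe transforms is due to Shimorin [S] and Hedenmalm–Shimorin [HS]. The second inequality below is Shimorin's, and the first is a first-order instance of the method of [HS]. We prove both directly.

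**Lemma 5.** *Let $k>1$, and let $g$ be holomorphic in $\mathbb D$ with $\int|g|^2p^{k-2}d^2w=1$. Then*
$$\int|A|^2|g|^2p^{k-2}d^2w\le M(k):=\frac1{k+1}+\Big(1+\sqrt{\tfrac{k-1}{k+1}}\Big)^2,\qquad \int|S|^2|g|^2p^{k-2}d^2w\le\frac{k+1}{k+3}.$$

*Proof.* Since $A$ and $S$ are bounded, by density we may assume that $g$ is a polynomial. Write $(b)_m=b(b+1)\cdots(b+m-1)$.

*Step 1: two adjoint operators.* Define
$$\langle F,G\rangle_n=\int F\bar G\,p^{k+2n-2}d^2w,\qquad \xi=-\frac{\bar w}p,\qquad D=-p^2\bar\partial,\qquad R_n=\partial+(k+2n)\xi .$$
Direct computation gives $D\xi=1$, $\partial\xi=-\xi^2$ and $DR_n=R_{n-1}D+(k+2n)$. Suppose that $F$ and $R_nG$ are $O(p^{-n-1})$, and that $G$ and $DF$ are $O(p^{-n})$. Integration by parts gives
$$\langle DF,G\rangle_n=\langle F,R_nG\rangle_{n+1}, \tag{4}$$
because the boundary term is $O(p^{k-1})$.

For a holomorphic $h=O(p^{-j})$ put $h^{[m]}=R_{j+m-1}\cdots R_jh$. This is a linear combination of the functions $h^{(i)}\xi^{m-i}$, so it is $O(p^{-j-m})$ by Cauchy's estimates. Induction and (4) give
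$$Dh^{[m]}=m(k+2j+m-1)h^{[m-1]},\qquad \|h^{[m]}\|_{j+m}^2=m!\,(k+2j)_m\|h\|_j^2. \tag{5}$$

*Step 2: the Prawitz coefficients.* Fix $0<t\le1$. Write $(z/f_w(z))^t=\sum c_n(w)z^n$ and $C_n=gc_n/p^n$. Each $c_n$ is bounded, by (3) and $|A|\le2$, so $C_n=O(p^{-n})$. Integrating (3) gives
$$\sum_{n\ge0}(n-t)\|C_n\|_n^2\le0. \tag{6}$$
Expand
$$\Big(\frac{f'(w)(\zeta-w)}{f(\zeta)-f(w)}\Big)^t=\sum_j\Phi_j(w)(\zeta-w)^j,$$
where the $\Phi_j$ are holomorphic. Substituting $\zeta-w=pz/(1+\bar wz)$ gives $(z/f_w)^t=\sum_j\Phi_jp^jz^j(1+\bar wz)^{t-j}$. Hence
$$C_n=g\sum_{j\le n}\Phi_j\frac{(j-t)_{n-j}}{(n-j)!}\,\xi^{n-j},\qquad\text{and so}\qquad DC_n=(n-1-t)C_{n-1}. \tag{7}$$
We shall also use Gauss's evaluation of ${}_2F_1(b,b+1;\kappa;1)$, valid for $\kappa>2b+1$:
$$E(b,\kappa):=\sum_{m\ge0}(m+b)\frac{(b)_m^2}{m!\,(\kappa)_m}=b\,\frac{\Gamma(\kappa)\Gamma(\kappa-2b-1)}{\Gamma(\kappa-b)\Gamma(\kappa-b-1)} .$$

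*Step 3: the bound for $A$.* Let $t<1$. Form $g^{[m]}$ with $j=0$, and put $h=C_1+\frac tkg^{[1]}$. By (5) and (7), $Dh=0$. So $h$ is holomorphic and $O(p^{-1})$, and we form $h^{[m]}$ with $j=1$. For $n\ge1$, repeated use of (4) gives
$$\langle h^{[n-1]},g^{[n]}\rangle_n=0,\qquad\langle C_n,g^{[n]}\rangle_n=(-t)_n,\qquad\langle C_n,h^{[n-1]}\rangle_n=(1-t)_{n-1}\|h\|_1^2 .$$
By Bessel's inequality,
$$\|C_n\|_n^2\ge\frac{(-t)_n^2}{n!\,(k)_n}+\frac{(1-t)_{n-1}^2}{(n-1)!\,(k+2)_{n-1}}\|h\|_1^2 .$$
Since $\|C_0\|_0=1$, inequality (6) yields $E(-t,k)+E(1-t,k+2)\|h\|_1^2\le0$. That is,
$$\|h\|_1^2\le\frac t{1-t}\cdot\frac{(k+t)(k+t-1)}{k(k+1)} .$$
Now $c_1=-tA$ and $\|C_1\|_1^2=t^2/k+\|h\|_1^2$. Thus
$$\int|A|^2|g|^2p^{k-2}d^2w\le\frac1k+\frac{(k+t)(k+t-1)}{t(1-t)k(k+1)}=\frac1{k+1}+\frac{k-1}{(k+1)t}+\frac1{1-t}.$$
The minimum of the right side over $t\in(0,1)$ is $M(k)$.

*Step 4: the bound for $S$.* Let $t=1$. Then $c_2=-S$, and $C_2$ is holomorphic by (7). Form $C_2^{[m]}$ with $j=2$. By (4) and (7), $\langle C_{m+2},C_2^{[m]}\rangle_{m+2}=m!\,\|C_2\|_2^2$. The Cauchy–Schwarz inequality and (5) give
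$$\|C_{m+2}\|_{m+2}^2\ge\frac{m!}{(k+4)_m}\|C_2\|_2^2 .$$
Now (6) yields $E(1,k+4)\|C_2\|_2^2\le1$, and $E(1,k+4)=\frac{k+3}{k+1}$. ∎

### 2.3. A supersolution

Put
$$\nu=\frac67,\qquad a=\frac{10}{21},\qquad L=-\Delta_h-\nu(1-\nu)=-\Delta_h-\frac6{49},\qquad \phi(w)=\Big(\frac{p}{|1-w|^2}\Big)^a .$$
The Green function of $L$ with respect to $\mu$ is [Bo, §4.1]
$$G(z,w)=\frac1{4\pi}\sum_{n\ge0}\frac{\Gamma(\nu+n)^2}{n!\,\Gamma(2\nu+n)}\,\sigma^{\nu+n},\qquad\sigma=\frac{(1-|z|^2)(1-|w|^2)}{|1-\bar zw|^2}.$$
For $s\ge\nu$ we have
$$\frac1{4\pi}\int\sigma^s\phi(w)\,d\mu(w)=\frac{\Gamma(s-a)\Gamma(s+a-1)}{\Gamma(s)^2}\,\phi(z). \tag{8}$$
To see this, pass to the upper half-plane, where $\phi=y^a$ and $d\mu=y^{-2}dx\,dy$. By affine invariance we may take $z=i$, so that $\sigma=4y/(x^2+(1+y)^2)$. The integrals in $x$ and then $y$ are beta integrals, and the duplication formula gives (8).

For fixed $z$, the measure $\sigma^{\nu+n}\phi\,d\mu$ is a constant multiple of $|g|^2p^{k-2}d^2w$, where
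$$k=\nu+a+n=n+\tfrac43,\qquad g(w)=(1-\bar zw)^{-\nu-n}(1-w)^{-a}.$$
By Lemma 5, the mean of $W$ with respect to this measure is at most $2.2\,M(k)+1.42\frac{k+1}{k+3}$. It is also at most $10.22$. This gives the following upper bounds $W_n$ for the mean.

| $n$ | 0 | 1 | 2 | 3 | $\ge4$ |
|---|---|---|---|---|---|
| upper bound for $M(k)$ | 2.328 | 2.965 | 3.237 | 3.394 | |
| $(k+1)/(k+3)$ | 7/13 | 5/8 | 13/19 | 8/11 | |
| $W_n$ | 5.89 | 7.42 | 8.10 | 8.50 | 10.22 |

By (8),
$$\chi(z):=\int G(z,w)W(w)\phi(w)\,d\mu(w)\le\phi(z)\sum_{n\ge0}\gamma_nW_n,\qquad\gamma_n=\frac{\Gamma(n+\frac8{21})\Gamma(n+\frac13)}{n!\,\Gamma(n+\frac{12}7)} .$$
Gauss's formula gives $\sum\gamma_n=(\frac8{21}\cdot\frac13)^{-1}=\frac{63}8$.

The ratios $\gamma_{n+1}/\gamma_n$ for $n=0,1,2$ are $\frac2{27},\frac{58}{171},\frac{175}{351}$. Hence
$$\gamma_1<0.075\,\gamma_0,\qquad\gamma_2<0.026\,\gamma_0,\qquad\gamma_3<0.013\,\gamma_0 .$$
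For $n\ge2$ we have $\gamma_{n+1}/\gamma_n\le n/(n+2)$, because
$$n(n+1)(n+\tfrac{12}7)-(n+2)(n+\tfrac8{21})(n+\tfrac13)=\tfrac{10n-16}{63}>0 .$$
So $n(n+1)\gamma_n$ decreases for $n\ge2$, and $\sum_{n\ge4}\gamma_n\le3\gamma_3<0.039\,\gamma_0$. Consequently
$$\frac1{\gamma_0}\sum_n\gamma_n(W_n-6.22)\le-0.33+0.075(1.2)+0.026(1.88)+0.013(2.28)+0.039(4)=-0.00548<0 .$$
It follows that $\chi\le6.22\cdot\frac{63}8\,\phi<49\phi$.

The function $A=\frac12pf''/f'-\bar w$ is not identically zero, since $\bar w/p$ is not holomorphic. So $\chi>0$. Also $L\chi=W\phi$, so $\chi$ is smooth, and by Lemma 4
$$\frac{-\Delta_h\chi}{\chi}=\frac6{49}+\frac{W\phi}{\chi}\ge\frac{6+W}{49}\ge\frac U{49}.$$
The identity
$$\int|\nabla u|^2d^2w=\int\frac{-\Delta_h\chi}{\chi}\,u^2d\mu+\int\chi^2|\nabla(u/\chi)|^2d^2w$$
now gives (2). This proves Theorem 1. ∎

## 3. Proof of Theorem 2

### 3.1. Polygons

As in [BT1], we divide the polygon according to the nearest boundary point and check signs on the interfaces. The running maximum used below comes from Kaplan's work on close-to-convex functions [K].

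Let $r=r(\beta)$. It suffices to find a locally bounded vector field $X$ on $\Omega$ such that, in the sense of distributions,
$$\operatorname{div}X-|X|^2\ge r^2/\delta^2. \tag{9}$$
Indeed, $\langle\operatorname{div}X,u^2\rangle=-2\int uX\cdot\nabla u\le\int|\nabla u|^2+\int|X|^2u^2$.

*A profile.* Put $\lambda=\sqrt{1/4-r^2}$. For $|s|\le\pi/2$ set
$$m=\int_0^s\frac{\lambda\cos t}{\frac12-\lambda\cos t}\,dt,\qquad q=\lambda\sin s,\qquad P=\tfrac12-\lambda\cos s .$$
The variable $m$ increases with $s$ through a symmetric interval. By (1), its length is
$$-\pi+2\int_0^{\pi/2}\frac{dt}{1-2\lambda\cos t}=-\pi+\frac{\pi-\arcsin2r}r=\beta .$$
Regard $q$ and $P$ as functions of $m\in[-\beta/2,\beta/2]$. Then
$$q'=P>0,\qquad P-P^2-q^2=r^2. \tag{10}$$
Moreover $P$ is convex, because $dP/dm=\frac12\tan s-\lambda\sin s$ increases with $s$.

*The field.* Traverse $\partial\Omega$ counterclockwise, pausing at each vertex to rotate the inward normal through the signed exterior angle. This gives a point $w(t)$ and a normal $n(t)=e^{i\vartheta(t)}$, both periodic with some period $T$. The angle $\vartheta$ is continuous and $\vartheta(t+T)=\vartheta(t)+2\pi$. By hypothesis, $\vartheta(t)-\vartheta(s)\ge-\beta$ for $s\le t$. Define
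$$\Theta(t)=\sup_{s\le t}\vartheta(s),\qquad m(t)=\frac\beta2+\vartheta(t)-\Theta(t)\in\Big[-\frac\beta2,\frac\beta2\Big].$$
The function $\Theta$ is nondecreasing. It is constant along each edge and during the pause at each re-entrant vertex.

A nearest boundary point of $z\in\Omega$ either lies inside an edge or is a re-entrant vertex. If it is unique, then $z=w(t)+\delta(z)n(t)$ for a unique $t$ modulo $T$. Identifying vectors with complex numbers, put
$$X(z)=\frac{-P(m(t))+i\,q(m(t))}{\delta(z)}\;n(t).$$

Finitely many segments and parabolic arcs divide $\Omega$ into cells, in each of which the nearest point belongs to one fixed edge or is one fixed vertex. In the cell of an edge, $m$ and $n$ are constant, so $\operatorname{div}X=P/\delta^2$. In the cell of a vertex, $(\delta,\vartheta)$ are polar coordinates and $m-\vartheta$ is constant, so $\operatorname{div}X=q'/\delta^2$. By (10), equality holds in (9) inside every cell.

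*The interfaces.* The field is continuous between the cell of an edge and the cell of one of its endpoints. At a point $z$ of any other interface there are two distinct nearest points $w_j=z-\delta n_j$, $j=1,2$. Label them so that $n_1=e^{2i\alpha}n_2$ with $0<\alpha\le\pi/2$, and choose their parameters with $t_2<t_1<t_2+T$.

The boundary arc from $w_2$ to $w_1$, followed by the segments from $w_1$ to $z$ and from $z$ to $w_2$, is a positively oriented simple closed polygon. Its total turning is
$$2\pi=\vartheta(t_1)-\vartheta(t_2)+\frac\pi2+(\pi-2\alpha)+\frac\pi2 .$$
So $\vartheta(t_1)-\vartheta(t_2)=2\alpha$. As $\Theta$ is nondecreasing, $m_1-m_2\le2\alpha$, where $m_j=m(t_j)$.

The unit normal to the interface pointing from cell 1 to cell 2 is $e=(n_1-n_2)/|n_1-n_2|$. Write $P_j=P(m_j)$ and $q_j=q(m_j)$. The singular part of $\operatorname{div}X$ on the interface has density
$$(X_2-X_1)\cdot e=\frac{(P_1+P_2)\sin\alpha-(q_1-q_2)\cos\alpha}{\delta}.$$
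If $m_1\le m_2$, this is nonnegative because $q$ increases. If $m_1>m_2$, convexity of $P$ gives
$$q_1-q_2=\int_{m_2}^{m_1}P\,dm\le\alpha(P_1+P_2),$$
and the density is nonnegative because $\alpha\cos\alpha\le\sin\alpha$. This proves (9), and hence (a).

### 3.2. The cone condition

**Lemma 6.** *A simple polygon satisfying the $\theta$-cone condition with $\pi/2<\theta<\pi$ turns back by at most $4\theta-2\pi$.*

*Proof.* We use Hopf's secant map. Let $\gamma$ be the counterclockwise arclength parametrization of the boundary, with period $\ell$. Let $\tau$ be its tangent angle, which jumps by the exterior angle at each vertex.

On the strip $s<t<s+\ell$ let $\Sigma(s,t)$ be the continuous argument of $\gamma(t)-\gamma(s)$ that equals $\tau(s)$ when $[s,t]$ contains no vertex. Then $\Sigma(s+\ell,t+\ell)=\Sigma(s,t)+2\pi$. The difference $\Sigma(t,s+\ell)-\Sigma(s,t)$ is an odd multiple of $\pi$, hence constant. Applying this twice shows that the constant is $\pi$.

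If $\gamma(s)$ is not a vertex, the function $\Sigma(s,\cdot)$ starts at $\tau(s)$ and ends at $\tau(s)+\pi$. By the cone condition its oscillation is at most $2\theta$. So for non-vertex parameters $s<t<s+\ell$,
$$\tau(s)+\pi-2\theta\le\Sigma(s,t)=\Sigma(t,s+\ell)-\pi\le\tau(t)+2\theta-\pi .$$
Thus $\tau(t)-\tau(s)\ge2\pi-4\theta$. Full circuits only add $2\pi$. ∎

*Proof of (b).* First let $\theta<\pi$. Fix $u\in C_0^1(\Omega)$ with support $K$, and fix $\eta>0$. Choose finitely many $w_j\in\partial\Omega$ such that $\min_j|z-w_j|\le\delta(z)+\eta$ on $K$. Let $V_j\subset\Omega^c$ be a closed convex sector of opening $2\pi-2\theta$ with vertex $w_j$, and let $Q\supset K$ be an open square.

Translate each $V_j$ by less than $\eta$, keeping it disjoint from $K$. We can arrange that the boundaries of $Q$ and of the $V_j$ meet only transversally, away from their vertices, and at most two at a point. The open set $Q\setminus\bigcup V_j$ then has connected complement and is locally a single sector at each boundary point. So its components are simple polygons.

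These polygons satisfy the $\theta$-cone condition. Indeed, a convex sector contains its translate with vertex at any of its points, and at points of $\partial Q$ there is an exterior half-plane. On $K$, the distance to the boundary of the polygons is at most $\delta+2\eta$. Lemma 6 and part (a) give
$$\int|\nabla u|^2\ge r(4\theta-2\pi)^2\int\frac{u^2}{(\delta+2\eta)^2}.$$
Now let $\eta\to0$.

If $\theta=\pi$, every component of $\Omega^c$ contains a ray, so $\Omega$ is simply connected. Since $\frac{6\pi}7+\arcsin\frac47>\pi$, we have $r(2\pi)<\frac27$, and Theorem 1 gives the bound.

For the comparison with [LS], put $r_0=\pi/4\theta<\frac12$. Since $\arcsin x<\pi x/2$ on $(0,1)$,
$$(4\theta-\pi)r_0+\arcsin2r_0=\pi-\pi r_0+\arcsin2r_0<\pi .$$
Hence $r(4\theta-2\pi)>r_0$.

Finally, write $\theta=\frac\pi2+\varepsilon$ and $2r(4\varepsilon)=\cos\omega$ with $0<\omega<\pi/2$. Equation (1) becomes $(\frac\pi2+2\varepsilon)\cos\omega=\frac\pi2+\omega$, so $\omega\le2\varepsilon$. Therefore $r(4\varepsilon)^2=\frac14(1-\sin^2\omega)\ge\frac14-\varepsilon^2$. ∎

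*Proof of (c).* Let $f:\mathbb D\to\Omega$ be close-to-convex, and fix $u\in C_0^1(\Omega)$. Choose $\rho<1$ with $\operatorname{supp}u\subset f(\rho\mathbb D)$. By Kaplan's theorem [K], the tangent to the curve $f(\{|z|=\rho\})$ turns back by less than $\pi$ along every arc. Each chord is parallel to a tangent of the arc it spans, so sufficiently fine inscribed polygons are simple and turn back by at most $\pi$. Apply (a) and let the mesh tend to zero. The result follows because the distance to $\partial f(\rho\mathbb D)$ is at most $\delta$ on $f(\rho\mathbb D)$. ∎

## 4. Proof of Theorem 3

We use the ground state of the slit plane ([D]; [BT1, Lemma 2]). Put $\kappa=\sqrt{c_*}$, and recall that $0.2<c_*<0.25$. There is a positive $C^1$ function $\psi$ on $(0,\pi]$ such that

* $-\psi''=c_*\psi/\sin^2\varphi$ on $(0,\pi/2)$;
* $\psi(\varphi)=\cos(\kappa(\pi-\varphi))$ on $[\pi/2,\pi]$;
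* near $0$, $\psi$ is $\varphi^s$ times an analytic function, with $s>1/2$.

In particular $\psi$ is concave and increasing, and $\psi\le1$.

In the strip $\Pi=(0,1)\times\mathbb R$ write $(x,y)=(\rho\sin\varphi,-\rho\cos\varphi)$ and $\Psi(x,y)=\psi(\varphi)$. In $\Pi$, the distance $\delta$ to $\partial\Omega_0$ is the distance to the single slit $\{0\}\times(-\infty,0]$. Hence $-\Delta\Psi=c_*\Psi/\delta^2$. Also $\Psi\Psi_x\to0$ as $x\to0$, locally uniformly in $y\ne0$.

For a compactly supported Lipschitz function $v$ on $\overline\Pi$ that vanishes near the origin, integration by parts therefore gives
$$\int_\Pi\Big(|\nabla(v\Psi)|^2-c_*\frac{(v\Psi)^2}{\delta^2}\Big)=J(v):=\int_\Pi\Psi^2|\nabla v|^2+\int_{\mathbb R}(v^2\Psi\Psi_x)(1,y)\,dy. \tag{11}$$
On the line $x=1$ we have $\Psi\Psi_x=-y\psi\psi'/(1+y^2)$ and $d\varphi=dy/(1+y^2)$.

We first estimate $J$ at the function
$$v_0(y)=\begin{cases}\frac23|y|^{-1/2},&y\le-1,\\ 1+y/3,&-1\le y\le0,\\ 1+c_*\operatorname{arsinh}y,&y\ge0.\end{cases}$$

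*The part $y<0$.* Here $\Psi^2\le\psi(\pi/2)^2=\cos^2(\kappa\pi/2)<\cos^2(0.7)<0.6$. Also $\int_{-\infty}^0v_0'^2\,dy=\frac16$ and $|y|v_0^2\le\frac49$. So this part contributes at most
$$\tfrac16\psi(\tfrac\pi2)^2+\tfrac49\int_0^{\pi/2}\psi\psi'\,d\varphi=\tfrac7{18}\psi(\tfrac\pi2)^2<0.24 .$$

*The part $y>0$.* Since $2\kappa<1$, concavity of the sine gives, on $x=1$,
$$\psi\psi'=\tfrac\kappa2\sin\big(2\kappa(\pi-\varphi)\big)\ge c_*\sin\varphi=c_*(1+y^2)^{-1/2}.$$
Using $\Psi\le1$ and $v_0^2\ge1+2c_*\operatorname{arsinh}y$, we find that this part contributes at most
$$\int_0^\infty\frac{c_*^2\,dy}{1+y^2}-c_*\int_0^\infty\frac{y\,(1+2c_*\operatorname{arsinh}y)}{(1+y^2)^{3/2}}\,dy=-c_*-\frac\pi2c_*^2<-0.26 .$$

Thus $J(v_0)<0$, and the integrals defining $J(v_0)$ converge absolutely.

Multiply $v_0$ by a cutoff that equals $1$ for $|y|\le R$ and falls linearly to $0$ at $|y|=2R$. This changes $J$ by $o(1)$ as $R\to\infty$, since $v_0$ grows only logarithmically. Then multiply by a logarithmic cutoff at the origin, whose Dirichlet integral can be made arbitrarily small. We obtain a function $v$, admissible in (11), with $J(v)<0$.

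Extend $v\Psi$ to be even and $2$-periodic in $x$. Multiply it by a cutoff that equals $1$ for $|x|\le N$ and falls linearly to $0$ at $|x|=N+1$, where $N$ is an integer. The resulting function $u_N$ lies in $H_0^1(\Omega_0)$, and
$$\int_{\Omega_0}\Big(|\nabla u_N|^2-c_*\frac{u_N^2}{\delta^2}\Big)=2N\,J(v)+O(1),$$
which is negative for large $N$. Any Hardy inequality on $C_0^1(\Omega_0)$ extends to $H_0^1(\Omega_0)$ by Fatou's lemma. Hence $H(\Omega_0)<c_*$. ∎
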